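\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[The threshold for critical Morrey rigidity]
{The Threshold for Critical Morrey Rigidity and Removable Singularities
of Stationary Navier--Stokes Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth stationary Navier--Stokes flow on $\R^n\setminus\{0\}$,
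$n\ge5$, with
\[
 \sup_{R>0}R^{q-n}\int_{B_R}|U|^q\,dx<\infty .
\]
We prove that $U=0$ if $q>(n-1)/2$. For every $n\ge8$ we construct a nonzero
smooth flow on $\R^n$ which satisfies the bound for all $q<(n-1)/2$. Hence the
cubic Morrey rigidity theorem, proved by Chen, Wang, Wang, Yang and Yu for
$n=4,5$ and left open for $n\ge6$, is true for $n=6$ and false for every
$n\ge8$. Dimension seven is the endpoint $q=(n-1)/2$, which we do not decide.

We also give an explicit singular suitable weak solution, with no force, in
every dimension $n\ge8$. In the positive direction, solutions in
$L^4\cap L^q$ with $q>(n-1)/2$ are smooth, and an isolated singularity is
removable under the supercritical condition
$\liminf_{r\to0}r^{-1}\int_{B_{2r}\setminus B_r}|u|^3\,dx=0$. In dimension five,
a suitable weak solution is smooth if its scaled Dirichlet energy stays bounded
at each point.
\end{abstract}

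\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the unforced stationary Navier--Stokes system
\begin{equation}\label{eq:NS}
 -\Delta u+(u\cdot\nabla)u+\nabla p=0,\qquad \diver u=0
\end{equation}
in open subsets of $\R^n$. Throughout, $n\ge5$. The rescaling
$u\mapsto\lambda u(\lambda\,\cdot)$, $p\mapsto\lambda^2p(\lambda\,\cdot)$
preserves both the system and the centered Morrey quantities
\[
 \cM_{q,n}(u):=\sup_{R>0}R^{q-n}\int_{B_R}|u|^q\,dx,\qquad 1\le q<\infty .
\]
Chen, Wang, Wang, Yang and Yu \cite{CWWYY} proved that a smooth solution on
$\R^5\setminus\{0\}$ with $\cM_{3,5}<\infty$ vanishes, and they obtained a
companion theorem on removable singularities. We strengthen both results, and we
show that the first one fails from dimension eight on. The main results are
Theorems \ref{thm:rigidity} and \ref{thm:entire}.

\subsection{Regularity criteria and removable singularities}

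Write $H=\frac12|u|^2+p$ for the head pressure. A \emph{weak solution} is a
distributional solution with $u\in H^1_\loc$ and $p\in L^1_\loc$. It is
\emph{suitable} if $uH\in L^1_\loc$ and
\begin{equation}\label{eq:LEI}
 \int|\nabla u|^2\phi\,dx\le
 \int\Bigl(\frac{|u|^2}2\Delta\phi+Hu\cdot\nabla\phi\Bigr)dx
 \qquad\text{for all }0\le\phi\in C_c^\infty .
\end{equation}
For $n=5$ this is the usual notion. In that dimension set
\[
 E_5(x,r)=r^{-1}\int_{B_r(x)}|\nabla u|^2,\qquad
 C_5(x,r)=r^{-2}\int_{B_r(x)}|u|^3 .
\]
Struwe \cite{St} proved that a suitable weak solution in dimension five is
regular at $x$ if $\limsup_{r\to0}E_5(x,r)$ is small, and that it is smooth
outside a closed set of zero one-dimensional Hausdorff measure. Dong and Strain
\cite{DS} proved partial regularity in dimension six. Li and Yu \cite{LiYu}
recently showed that smallness of $E_5$ at one scale suffices. Regular solutions
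of the forced problem are now known to exist in all dimensions \cite{LY,WY}.
Whether a given suitable weak solution is regular is a separate question.

For isolated singularities, Kim and Kozono \cite{KK} proved removability when
$u\in L^n$ or $u=o(|x|^{-1})$. Bang, Gui, Liu, Wang and Xie \cite{BGLWX} allowed
$u=O(|x|^{-1})$. In \cite[Theorem 1.1]{CWWYY} the dimension is five, the
solution is suitable, and either $E_5(0,r)$ or $C_5(0,r)$ is bounded. All these
conditions are scale invariant. Our first theorem allows faster growth by a
power of $r$, and it does not assume that the equations hold across the origin.

\begin{Thm}\label{thm:removable}
Let $(u,p)$ be a smooth solution of \eqref{eq:NS} in
$B_1\setminus\{0\}\subset\R^n$, $n\ge5$. If
\begin{equation}\label{eq:flux}
 \liminf_{r\downarrow0}\ \frac1r\int_{B_{2r}\setminus B_r}|u|^3\,dx=0,
\end{equation}
then $(u,p)$ extends to a smooth solution in $B_1$.
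\end{Thm}

\begin{Rem}
Condition \eqref{eq:flux} holds if $u=o(|x|^{-(n-1)/3})$. For $n=5$ it holds if
$C_5(0,r)=o(r^{-1})$. It also holds if $E_5(0,r)=o(r^{-2/3})$. In that case the
Sobolev--Poincar\'e inequality gives $\int_{B_r}|u-(u)_{B_r}|^3=o(r)$, and
summation over dyadic balls gives $(u)_{B_r}=o(r^{-4/3})$. The potential flow
$\nabla|x|^{2-n}$ shows that some growth condition is necessary. We do not claim
that \eqref{eq:flux} is optimal.
\end{Rem}

Under the hypotheses on $E_5$ or $C_5$ used in \cite{CWWYY}, the singularities
need not be assumed isolated.

\begin{Thm}\label{thm:five}
Let $(u,p)$ be a suitable weak solution in an open set $G\subset\R^5$. Suppose
that at each $x\in G$ at least one of $\limsup_{r\downarrow0}E_5(x,r)$ and
$\limsup_{r\downarrow0}C_5(x,r)$ is finite. Then $(u,p)$ is smooth in $G$.
\end{Thm}

No uniformity in $x$ is required. The next two theorems concern Lebesgue spaces.

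\begin{Thm}\label{thm:Lq}
Let $n\ge5$ and $q>\frac{n-1}2$. Let $(u,p)$ be a distributional solution of
\eqref{eq:NS} in $B_1$ with $u\in L^4_\loc(B_1)$ and $\|u\|_{L^q(B_1)}\le M$.
Then $(u,p)$ is smooth in $B_1$, and
\begin{equation}\label{eq:apriori}
 \sup_{B_{1/8}}|u|\le C(n,q,M).
\end{equation}
\end{Thm}

Write $x=(x',x_n)$ with $x'\in\R^{n-1}$.

\begin{Thm}\label{thm:singular}
Let $n\ge8$ and $\kappa=\frac{2(n-5)}{n-1}$. Then
\begin{equation}\label{eq:cone}
 U_*(x)=\frac{\kappa}{|x'|^2}\bigl(x',\,-(n-3)x_n\bigr),\qquad
 P_*(x)=\frac{(n-3)\kappa-\kappa^2/2}{|x'|^2}
\end{equation}
is a suitable weak solution of \eqref{eq:NS} in $\R^n$, with equality in
\eqref{eq:LEI}. It satisfies $P_*\in L^{3/2}_\loc$ and
$U_*\in H^1_\loc\cap L^q_\loc$ for all $q<\frac{n-1}2$, in particular for $q=3$.
It is unbounded near every point of the $x_n$-axis.
\end{Thm}

\begin{Rem}
Criteria like Theorem \ref{thm:Lq}, with $L^4$ to justify the equation for $H$
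and an exponent above $n/2$ to control the drift, go back to Frehse and
R\r{u}\v{z}i\v{c}ka \cite{FR1,FR2}. For $n\ge9$ our $L^4$ hypothesis is
redundant, and Theorem \ref{thm:singular} shows that the number $\frac{n-1}2$
cannot be lowered. Theorem \ref{thm:singular} also disproves interior regularity
of suitable weak solutions for $n\ge8$. We know of no earlier singular $H^1$
solution of \eqref{eq:NS}. The solutions obtained by convex integration in
\cite{Luo} are constructed in a much weaker class.
\end{Rem}

\subsection{Rigidity of scale-invariant flows and its failure}

\v{S}ver\'ak \cite{Sv} showed that in dimensions four and higher there is no
nonzero smooth $(-1)$-homogeneous solution on $\R^n\setminus\{0\}$. In
\cite{BGLWX} homogeneity was replaced by the bound $|U|\le C|x|^{-1}$. Gui, Liu,
Wang and Xie \cite{GLWX} recently weakened this to $|U|\le C|x'|^{-1}$ for
$n\ge5$, allowing a singular axis. Rigidity under the integral condition
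$\cM_{3,n}(U)<\infty$ is proved in \cite[Theorems 1.4 and 1.11]{CWWYY} in
dimensions five and four, and \cite[Remark 1.12]{CWWYY} leaves $n\ge6$ open.

\begin{Thm}\label{thm:rigidity}
Let $n\ge5$ and $q>\frac{n-1}2$, and let $(U,P)$ be a smooth solution of
\eqref{eq:NS} in $\R^n\setminus\{0\}$. Suppose that $\cM_{q,n}(U)<\infty$, or
merely that
\begin{equation}\label{eq:liminf}
 \liminf_{R\downarrow0}R^{q-n}\int_{B_R}|U|^q\,dx<\infty,\qquad
 \liminf_{R\uparrow\infty}R^{q-n}\int_{B_R}|U|^q\,dx<\infty .
\end{equation}
Then $U\equiv0$ and $P$ is constant.
\end{Thm}

\begin{Thm}\label{thm:entire}
For every $n\ge8$ there is a solution $(U,P)\in C^\infty(\R^n)$ of
\eqref{eq:NS} with $U\not\equiv0$ and
\begin{equation}\label{eq:entire}
 |U(x)|\le\frac{C|x|}{1+|x'|^2},\qquad |P(x)|\le\frac C{1+|x'|^2}.
\end{equation}
It satisfies $\cM_{q,n}(U)<\infty$ for every $1\le q<\frac{n-1}2$, and
\begin{equation}\label{eq:all}
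 \sup_{R>0}\Bigl(R^{3-n}\int_{B_R}\bigl(|U|^3+|P|^{3/2}\bigr)dx
 +R^{4-n}\int_{B_R}|\nabla U|^2\,dx\Bigr)<\infty .
\end{equation}
\end{Thm}

\begin{Rem}
Thus cubic Morrey rigidity holds for $n=6$ and fails for all $n\ge8$. For $n=5$
the exponent $3$ of \cite{CWWYY} may be replaced by any $q>2$. By
\eqref{eq:entire}, when $n\ge8$ the hypothesis of \cite{GLWX} cannot be relaxed
to the scale-invariant bound $|U|\le C|x|\,|x'|^{-2}$, even for smooth solutions.
\end{Rem}

\begin{Rem}
We do not settle the endpoint $q=\frac{n-1}2$. In particular, cubic Morrey
rigidity remains open in exactly one dimension, $n=7$. We also have no
counterexample below the endpoint when $n\le7$, and we do not decide whether all
suitable weak solutions are smooth for $n=5,6,7$.
\end{Rem}

\subsection{Main ideas}

\step{1. An upper bound for $H$ gives regularity.}
This principle is due to Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR1,FR2}.
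Quantitative forms appear in \cite[Proposition 2.3]{LY}, \cite{GLWX} and
\cite[Appendix B]{LZZ}. We include a proof of the form we need, which uses only
$\|u\|_{L^2}$ and $\|p\|_{L^1}$. It rests on the radial identity that also
underlies the flux $\Xi_2$ of \cite{CWWYY}.

\step{2. The drift is estimated on spheres.}
The function $H$ is a subsolution of $-\Delta+u\cdot\nabla$. In \cite{CWWYY} the
drift term is absorbed by the Sobolev inequality on annuli, which requires
$3>n/2$. On a well-chosen sphere the dimension drops by one, and
$q>\frac{n-1}2$ is enough. This linear fact is known; see Albritton and Dong
\cite{AD}, and \cite{FR3} for an earlier dimension reduction. It is also shown
in \cite{AD} that less integrable drifts can carry a singularity of a passive
scalar in from the boundary.

\step{3. At a puncture only the energy flux matters.}
We apply to $H$ a convex function of linear growth, in place of the power
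$H_+^{3/2}$ used in \cite{CWWYY}. The cutoff error is then cubic in $u$, which
leads to \eqref{eq:flux}.

\step{4. The counterexamples are two opposed jets.}
We take a velocity that is affine in $x_n$, a classical device \cite{Bu,Lin}.
The system reduces to a Lane--Emden equation in $\R^{n-1}$ with a drift
determined by the solution. Its homogeneous solution gives \eqref{eq:cone}. The
main work is to prove that its regular solution stays positive. We do so with an
explicit invariant region, the same for all $n\ge8$.

\medskip
Section \ref{sec:prelim} contains the estimates involving the head pressure.
Sections \ref{sec:Lq} and \ref{sec:removable} prove the local regularity
theorems, and Section \ref{sec:rigidity} deduces rigidity. Section
\ref{sec:examples} constructs the counterexamples and can be read on its own.

\section{Preliminaries and the head-pressure mechanism}\label{sec:prelim}

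Put
$|\Omega|^2=\frac12\sum_{i,j}(\partial_iu_j-\partial_ju_i)^2
=|\nabla u|^2-\partial_iu_j\,\partial_ju_i$.
A weak solution satisfies $-\Delta p=\partial_iu_j\,\partial_ju_i$. For a
suitable one, this and \eqref{eq:LEI} give
\begin{equation}\label{eq:head}
 \int|\Omega|^2\phi\,dx\le\int H(\Delta\phi+u\cdot\nabla\phi)\,dx
 \qquad\text{for all }0\le\phi\in C_c^\infty .
\end{equation}
For smooth solutions, $-\Delta H+u\cdot\nabla H=-|\Omega|^2$.

We use two standard interior estimates. Let $G'\Subset G$ be bounded domains,
and let $(u,p)$ be a distributional solution with $u\in L^2(G)$. Write
$I_1F=|x|^{1-n}*F$. Then, for $1<s<\infty$,
\begin{gather}
 |u|\le C\bigl(I_1(\1_G|u|^2)+\|u\|_{L^2(G)}^2+\|u\|_{L^1(G)}\bigr)
 \quad\text{a.e. in }G',\label{eq:S1}\\
 \|\nabla u\|_{L^s(G')}+\inf_{c\in\R}\|p-c\|_{L^s(G')}
 \le C\bigl(\|u\|_{L^{2s}(G)}^2+\|u\|_{L^1(G)}\bigr).\label{eq:S2}
\end{gather}
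To see this, let $(w,\pi)$ be the Stokes potential of
$-\diver(\1_Gu\otimes u)$ in $\R^n$. Then $|w|\le CI_1(\1_G|u|^2)$, and
$\nabla w$ and $\pi$ obey the Calder\'on--Zygmund estimate. In $G$ the field
$u-w$ is biharmonic and $\nabla(p-\pi)=\Delta(u-w)$. So $u-w$, $\nabla(p-\pi)$
and their derivatives are bounded in the interior by $\|u-w\|_{L^1(G)}$. We also
use the standard fact that locally bounded solutions are smooth.

\subsection{The radial monotonicity identity}

For a center $z$, let $u_\nu=u\cdot(x-z)/|x-z|$. When $h:=-H\ge0$, define the
scale-invariant quantity
\[
 \Theta(z,r)=r^{2-n}\int_{B_r(z)}\Bigl(\frac{n-2}2|u|^2+nh\Bigr)dx .
\]

\begin{Lem}\label{lem:mono}
Let $(u,p)$ be a weak solution near $\overline{B_8}$ with $h\ge0$. If
$B_s(z)\subset B_8$ and $0<r<s$, then
\begin{equation}\label{eq:mono}
 \Theta(z,s)-\Theta(z,r)=\int_{B_s(z)\setminus B_r(z)}
 \frac{2h+(n-2)u_\nu^2}{|x-z|^{n-2}}\,dx .
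\end{equation}
Moreover,
\begin{equation}\label{eq:trace}
 \int h\varphi^2\,dx\le C_n\Theta(0,8)\int|\nabla\varphi|^2\,dx
 \qquad\text{for all }\varphi\in H^1_0(B_3).
\end{equation}
\end{Lem}

\begin{proof}
Test the momentum equation with $\psi(|x-z|)(x-z)$, where
$\psi\in C_c^\infty([0,s))$ is constant near $0$. This field is the gradient of
a test function, so the viscous term vanishes and
\[
 \int\bigl[\psi\,(|u|^2+np)+|x-z|\,\psi'\,(u_\nu^2+p)\bigr]dx=0 .
\]
Let $\psi$ approach $\1_{[0,r]}$ and substitute $p=-h-\frac12|u|^2$. For almost
every $r$,
\begin{equation}\label{eq:virial}
 \int_{B_r(z)}\Bigl(\frac{n-2}2|u|^2+nh\Bigr)dx
 =r\int_{\partial B_r(z)}\Bigl(\frac12|u|^2+h-u_\nu^2\Bigr)dS .
\end{equation}
Hence $\partial_r\Theta=r^{2-n}\int_{\partial B_r(z)}(2h+(n-2)u_\nu^2)\,dS$,
which is \eqref{eq:mono}.

Let $N$ be the Newtonian potential of $h\1_{B_3}$. For $|z|\le4$,
\eqref{eq:mono} gives
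\[
 \int_{B_4(z)}h\,|x-z|^{2-n}\,dx\le\Theta(z,4)\le2^{n-2}\Theta(0,8).
\]
If $x\in B_3$ and either $x\notin B_4(z)$ or $|z|>4$, the kernel is at most one.
Thus $N\le C\Theta(0,8)$ on $\R^n$. We may assume that $N>0$. Mollify $N$ and
$h\1_{B_3}$, and test $-\Delta N_\eps=(h\1_{B_3})_\eps$ with
$\varphi^2/N_\eps$. This gives
$\int(h\1_{B_3})_\eps\varphi^2/N_\eps\le\int|\nabla\varphi|^2$, and Fatou's
lemma yields \eqref{eq:trace}.
\end{proof}

\subsection{Regularity from an upper bound on the head pressure}

\begin{Prop}\label{prop:FR}
Let $(u,p)$ be a suitable weak solution in $B_1$ with $H\le K$ and
$\int_{B_1}(|u|^2+|p|)\le K$. Then $(u,p)$ is smooth in $B_{1/2}$, and
$|u|\le C(n,K)$ there.
\end{Prop}

\begin{proof}
Replace $p$ by $p-K$, so that $h\ge0$. Constants below depend only on $n$ and
$K$. By \eqref{eq:mono}, $\Theta(z,r)\le C$ for $z\in B_{3/4}$ and $r\le1/8$.

\step{Step 1. Decay of $\Theta$.}
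We claim that $\Theta(z,r/8)\le\theta\,\Theta(z,r)$ for these $z$ and $r$, with
$\theta=\theta(n,K)<1$. Translate and rescale so that $z=0$ and $r=8$. Put
$T=\Theta(0,8)$ and $D=T-\Theta(0,1)$. Then $D\le T\le C$, and \eqref{eq:mono}
gives
\begin{equation}\label{eq:D}
 \int_{B_8\setminus B_1}(h+u_\nu^2)\,dx\le CD .
\end{equation}
Let $0\le\xi\in C_c^\infty(B_3)$ equal one on $B_2$. By \eqref{eq:LEI} with
$\phi=\xi^2$, the Cauchy--Schwarz inequality and \eqref{eq:trace},
\[
 \|\nabla(\xi u)\|_2^2\le CT+C\int h\,\xi|u|\,dx
 \le CT+CT\|\nabla(\xi u)\|_2 .
\]
So $\|\nabla(\xi u)\|_2\le C$, and \eqref{eq:trace} gives
$\int_{B_2}h|u|^2\le CT$. Now use \eqref{eq:head} with $\phi\in C_c^\infty(B_2)$
equal to one on $B_{3/2}$. By \eqref{eq:D},
\begin{equation}\label{eq:vort}
 \int_{B_{3/2}}|\Omega|^2\,dx\le C\int_{B_2\setminus B_1}h(1+|u|)\,dx
 \le C(DT)^{1/2}.
\end{equation}

Choose $s\in(\frac54,\frac32)$ with $\int_{\partial B_s}u_\nu^2\le CD$. Let
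$\nabla\psi$ be the orthogonal projection of $u$ onto gradients in $L^2(B_s)$,
where $\psi$ has mean zero. Since
$\|\nabla\psi\|_2^2=\int_{\partial B_s}u_\nu\psi$, the trace inequality gives
$\|\nabla\psi\|_2^2\le CD$. The Poincar\'e inequality for one-forms on a ball
\cite{IL} states that the $L^2$ distance from $u$ to the gradients is at most
$C\|\Omega\|_{L^2(B_s)}$. With \eqref{eq:vort} we get
$\int_{B_{5/4}}|u|^2\le C(DT)^{1/2}$. Averaging \eqref{eq:virial} over
$1<r<\frac54$ now yields
\[
 T=D+\Theta(0,1)\le CD+C\int_{B_{5/4}}|u|^2\,dx\le C(DT)^{1/2}.
\]
Thus $D\ge T/C^2$, which proves the claim.

\step{Step 2. Bootstrap.}
Iterating Step 1, we find $\lambda=\lambda(n,K)\in(1,2)$ such that
$F=\1_{B_b}|u|^2$, with $b=3/4$, satisfies
\begin{equation}\label{eq:Morrey}
 \int_{B_r(z)}F\,dx\le Cr^{n-\lambda}\qquad\text{for all }z\in\R^n,\ r>0 .
\end{equation}
Let $\mathsf M$ be the maximal operator. As in \cite{He}, \eqref{eq:Morrey} gives
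$I_1F\le C\delta\,\mathsf MF+C\delta^{1-\lambda}$ for every $\delta>0$. Hence
$(I_1F)^2\le C(\mathsf MF)^{2-2/\lambda}$. On $B_r(z)$ we have
$\mathsf MF\le\mathsf M(\1_{B_{2r}(z)}F)+Cr^{-\lambda}$. Since $2-2/\lambda<1$,
the weak $(1,1)$ estimate for $\mathsf M$ gives
\[
 \int_{B_r(z)}(I_1F)^2\,dx\le Cr^{n-(2\lambda-2)} .
\]
By \eqref{eq:S1}, \eqref{eq:Morrey} therefore holds with $2\lambda-2$ in place
of $\lambda$ and any smaller $b$. Each such step doubles $2-\lambda$, and we may
increase $\lambda$ slightly to avoid the value $1$. After finitely many steps we
have $\lambda<1$ and $b>1/2$. Then $I_1F$ is bounded, and \eqref{eq:S1} bounds
$u$ in $B_{1/2}$.
\end{proof}

\subsection{Local boundedness of subsolutions}

The following estimate is known \cite{AD}. We recall its proof, since the
exponent $\frac{n-1}2$ enters here.

\begin{Lem}\label{lem:Moser}
Let $q>\frac{n-1}2$. Let $b$ and $w$ be smooth in $\overline{B_1}$, with
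$\diver b=0$, $\|b\|_{L^q(B_1)}\le M$ and $-\Delta w+b\cdot\nabla w\le0$. Then
$\sup_{B_{1/2}}w\le C(n,q,M)\|w_+\|_{L^1(B_1)}$.
\end{Lem}

\begin{proof}
For $s\ge2$ put $W=w_+^{s/2}$ and $\Phi(r)=\int_{B_r}|\nabla W|^2$. Multiply the
inequality by $sw_+^{s-1}$ and integrate over $B_r$. Since $4(s-1)/s\ge2$,
\[
 2\Phi(r)\le\int_{\partial B_r}\bigl(2W|\nabla W|+|b|W^2\bigr)dS .
\]
Let $\frac12\le r_1<r_2\le1$, $d=r_2-r_1$ and $L=\int_{B_{r_2}}W^2$. Choose
$r\in(r_1,r_2)$ so that the integrals of $|b|^q$, $W^2$ and $|\nabla W|^2$ over
$\partial B_r$ are each at most $4/d$ times their integrals over $B_{r_2}$. The
Gagliardo--Nirenberg inequality on $\partial B_r$ reads
\[
 \|W\|_{L^{2q/(q-1)}}\le C\|W\|_{H^1}^\vartheta\|W\|_{L^2}^{1-\vartheta},
 \qquad\vartheta=\frac{n-1}{2q}<1 .
\]
By the inequalities of H\"older and Young,
\[
 \Phi(r_1)\le\frac Cd\bigl(L\Phi(r_2)\bigr)^{1/2}
 +\frac{CM}{d^{1+1/q}}\bigl(\Phi(r_2)+L\bigr)^\vartheta L^{1-\vartheta}
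 \le\frac12\Phi(r_2)+Cd^{-\alpha}L,
\]
where $C$ and $\alpha$ do not depend on $s$. The iteration lemma
\cite[Ch.~V, Lemma 3.1]{Gi} removes the term $\frac12\Phi(r_2)$. By Sobolev's
inequality,
\[
 \|w_+\|_{L^{sn/(n-2)}(B_{r_1})}\le(Cd^{-\alpha})^{1/s}\|w_+\|_{L^s(B_{r_2})} .
\]
Moser's iteration, started at $s=2$, gives for some $\alpha'>0$
\[
 \sup_{B_{r_1}}w_+\le Cd^{-\alpha'}\|w_+\|_{L^2(B_{r_2})}
 \le\frac12\sup_{B_{r_2}}w_++Cd^{-2\alpha'}\|w_+\|_{L^1(B_1)} .
\]
A second use of the iteration lemma finishes the proof.
\end{proof}

\section{The Lebesgue regularity criterion: proof of Theorem \ref{thm:Lq}}
\label{sec:Lq}

By Proposition \ref{prop:FR}, it is enough to bound $H$ from above. The $L^4$
hypothesis serves only to approximate $H$ by smooth subsolutions, and the $L^4$
norm does not enter the estimate.

\begin{proof}[Proof of Theorem \ref{thm:Lq}]
Estimate \eqref{eq:S2} with $s=2$ gives $u\in H^1_\loc$ and $p\in L^2_\loc$. So
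$u\phi$ is an admissible test field, and the solution is suitable. Since
$(u\cdot\nabla)u\in L^{4/3}_\loc$ and $-\Delta p=\diver((u\cdot\nabla)u)$, we
have $H\in W^{1,4/3}_\loc$. Thus $u\cdot\nabla H\in L^1_\loc$, and
\eqref{eq:head} says that $-\Delta H+u\cdot\nabla H\le0$. By \eqref{eq:S2} with
$s=q/2>1$, we may normalize $p$ so that
$\int_{B_{3/4}}(|u|^2+|p|)\le C(n,q,M)$.

The mollifications $u_\eps$ and $H_\eps$ satisfy
\[
 -\Delta H_\eps+u_\eps\cdot\nabla H_\eps\le
 F^\eps:=u_\eps\cdot\nabla H_\eps-(u\cdot\nabla H)_\eps .
\]
Here $F^\eps\to0$ in $L^1(B_{3/4})$, because $u_\eps\to u$ in $L^4$ and
$\nabla H_\eps\to\nabla H$ in $L^{4/3}$. Solve
\[
 -\Delta\psi^\eps+u_\eps\cdot\nabla\psi^\eps=F^\eps\ \text{ in }B_{3/4},
 \qquad\psi^\eps=0\ \text{ on }\partial B_{3/4}.
\]
Test this equation with the truncation $T_k\psi^\eps$ of $\psi^\eps$ at the
levels $\pm k$. The drift term vanishes, so
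$\|\nabla T_k\psi^\eps\|_2^2\le k\|F^\eps\|_1$. By Sobolev's inequality,
\[
 |\{|\psi^\eps|>k\}|\le C_n\bigl(\|F^\eps\|_1/k\bigr)^{n/(n-2)}.
\]
Hence $\|\psi^\eps\|_1\le C_n\|F^\eps\|_1\to0$.

The function $H_\eps-\psi^\eps$ is a smooth subsolution in $\overline{B_{3/4}}$
and tends to $H$ in $L^1$. Lemma \ref{lem:Moser}, rescaled, gives
$H\le C(n,q,M)$ in $B_{3/8}$. Proposition \ref{prop:FR}, rescaled, gives
smoothness in $B_{3/16}$ and \eqref{eq:apriori}. The same argument applies in a
small ball around any point of $B_1$.
\end{proof}

\section{Removable singularities: proof of Theorems \ref{thm:removable} and
\ref{thm:five}}\label{sec:removable}

Both proofs extend the maximum principle for $H$ across the singular set. Given
$k>0$, fix $\beta\in C^\infty(\R)$ with $\beta=0$ on $(-\infty,k]$,
$0\le\beta'\le1$, and $\beta''>0$ on $(k,\infty)$.

\begin{Lem}\label{lem:max}
Let $S$ be a compact subset of an open ball $B$ with $B\setminus S$ connected.
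Let $(u,p)$ be a smooth solution in $\overline B\setminus S$ with $H<k$ on
$\partial B$. Suppose that there are Lipschitz functions $0\le\chi_j\le1$, each
vanishing near $S$, such that $\chi_j\to1$ pointwise in $B\setminus S$ and
\begin{equation}\label{eq:max}
 \limsup_{j\to\infty}\int_B\chi_j\,(\Delta-u\cdot\nabla)\beta(H)\,dx\le0 .
\end{equation}
Then $H\le k$ in $B\setminus S$.
\end{Lem}

\begin{proof}
We have
$(\Delta-u\cdot\nabla)\beta(H)=\beta''(H)|\nabla H|^2+\beta'(H)|\Omega|^2$.
By Fatou's lemma, $\nabla H=0$ on $\{H>k\}$. So $\beta(H)$ is constant in
$B\setminus S$, and it vanishes near $\partial B$.
\end{proof}

\subsection{An isolated singularity}

\begin{proof}[Proof of Theorem \ref{thm:removable}]
After a rescaling, the solution is smooth in $\overline{B_1}\setminus\{0\}$.
Below, $r\to0$ along a sequence for which
$\|u\|_{L^3(B_{2r}\setminus B_r)}=o(r^{1/3})$. Fix a smooth radial function
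$0\le\chi\le1$ with $\chi=0$ on $B_{5/4}$ and $\chi=1$ outside $B_{7/4}$, and
put $\chi_r(x)=\chi(x/r)$.

\step{Step 1. The head pressure is bounded above.}
By \eqref{eq:S2} with $s=3/2$ and scaling, there are constants $c_r$ with
\[
 \|H-c_r\|_{L^{3/2}(B_{7r/4}\setminus B_{5r/4})}
 \le C\|u\|_{L^3(B_{2r}\setminus B_r)}^2
 +Cr^{n/3-1}\|u\|_{L^3(B_{2r}\setminus B_r)}=o(r^{2/3}).
\]
Also $\|\Delta\chi_r\|_3+\|u\cdot\nabla\chi_r\|_3\le Cr^{-2/3}$. Therefore
\begin{equation}\label{eq:errors}
 \int\bigl(|H-c_r|+|u|^2\bigr)
 \bigl(|\Delta\chi_r|+|u\cdot\nabla\chi_r|\bigr)dx\longrightarrow0 .
\end{equation}
The integral $\int u\cdot\nabla\chi_r$ equals the flux of $u$ through any sphere
about the origin. It is $O(r^{(2n-2)/3})$, so it is zero. Clearly
$\int\Delta\chi_r=0$ as well. Take $k>\max_{\partial B_1}|H|$. Then
\[
 \int_{B_1}\chi_r(\Delta-u\cdot\nabla)\beta(H)\,dx
 =\int\bigl(\beta(H)-\beta(c_r)\bigr)(\Delta\chi_r+u\cdot\nabla\chi_r)\,dx
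 \longrightarrow0
\]
by \eqref{eq:errors}. Lemma \ref{lem:max} gives $H\le k$ in $B_1\setminus\{0\}$.

\step{Step 2. Extension as a weak solution.}
Let $0\le\xi\in C_c^\infty(B_1)$ equal one near the origin. Multiply the
classical identity
\begin{equation}\label{eq:energy}
 |\nabla u|^2=\diver\bigl(\nabla\tfrac12|u|^2-uH\bigr)
\end{equation}
by $\xi\chi_r$ and integrate. For small $r$, the terms containing derivatives of
$\chi_r$ add up to
$\int(\frac12|u|^2\Delta\chi_r+(H-c_r)u\cdot\nabla\chi_r)$, which tends to zero
by \eqref{eq:errors}. Hence $\nabla u\in L^2(B_1\setminus\{0\})$, and equality
holds in \eqref{eq:LEI} for $\phi=\xi$.

The half-balls $B_1\cap\{\pm x_1>0\}$ are Lipschitz domains that avoid the
origin. On each of them, the Sobolev--Poincar\'e inequality gives
$u\in L^{2n/(n-2)}$. So $\nabla p=\diver(\nabla u-u\otimes u)$ lies in
$W^{-1,n/(n-2)}$, and Ne\v{c}as' theorem gives $p\in L^{n/(n-2)}$; see
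\cite[Ch.~III]{Ga}. Thus $u$, $\nabla u$, $u\otimes u$ and $p$ belong to
$L^{n/(n-2)}(B_1)$. Since $\|\nabla\chi_r\|_{L^{n/2}}\to0$, multiplying test
functions by $\chi_r$ shows that $u\in H^1(B_1)$ and that \eqref{eq:NS} holds
across the origin.

\step{Step 3. Suitability.}
Lemma \ref{lem:mono} does not require suitability. Applied to a rescaling of
$(u,p-k)$, \eqref{eq:trace} shows that $(k-H)|u|^2$ is integrable near the
origin. Hence $uH\in L^1(B_1)$. Write a test function as
$\phi=\phi(0)\xi+\phi_0$. Since $\phi_0(0)=0$, the gradients
$\nabla(\phi_0\chi_r)$ are uniformly bounded. Test \eqref{eq:energy} with
$\phi_0\chi_r$ and use dominated convergence. This gives equality in
\eqref{eq:LEI} for $\phi_0$, and so for $\phi$. The solution is therefore
suitable, and Proposition \ref{prop:FR} applies.
\end{proof}

\subsection{General singular sets in dimension five}

We use two known facts about suitable weak solutions in dimension five. The
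singular set $S$ is closed and $\mathcal H^1(S)=0$ \cite{St}. If $E_5(x,r)$ or
$C_5(x,r)$ is bounded as $r\to0$, then so is
$r^{-2}\int_{B_r(x)}(|u|^3+|p|^{3/2})$ \cite[Lemmas 5.1 and 5.2]{CWWYY}.

\begin{proof}[Proof of Theorem \ref{thm:five}]
Fix $x_0\in G$. Since $\mathcal H^1(S)=0$, there is a ball $B\Subset G$ centered
at $x_0$ whose boundary misses $S$. Then $S\cap B$ is compact and $B\setminus S$
is connected. Take $k>\max_{\partial B}|H|$, and put
$\chi_{x,r}=\chi_r(\cdot-x)$.

For $\ell\ge1$, let $S_\ell$ be the set of $x\in S\cap B$ such that
\[
 \int_B|H|\bigl(|\Delta\chi_{x,r}|+|u||\nabla\chi_{x,r}|\bigr)\le\ell r
 \qquad\text{for all }r<1/\ell .
\]
By the second fact and H\"older's inequality, $S\cap B=\bigcup_\ell S_\ell$.
Given $0<\eps<1$, cover each $S_\ell$ by open balls centered in $S_\ell$ whose
radii add up to less than $\eps2^{-\ell}/\ell$. Extract a finite cover
$\{B_{r_i}(x_i)\}$ of $S\cap B$, and set $\chi^\eps=\min_i\chi_{x_i,r_i}$.

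This function vanishes near $S\cap B$, and it tends to one in $B\setminus S$ as
$\eps\to0$. We have $|\nabla\chi^\eps|\le\sum_i|\nabla\chi_{x_i,r_i}|$. By
Kato's inequality, $\Delta\chi^\eps\le\sum_i|\Delta\chi_{x_i,r_i}|$ in
distributions. Since $0\le\beta(H)\le|H|$, integration by parts gives
\[
 \int_B\chi^\eps(\Delta-u\cdot\nabla)\beta(H)\,dx\le\eps .
\]
By Lemma \ref{lem:max}, $H\le k$ almost everywhere in $B$. Proposition
\ref{prop:FR} shows that $x_0$ is regular.
\end{proof}

\section{Morrey rigidity above the threshold: proof of Theorem
\ref{thm:rigidity}}\label{sec:rigidity}

We apply \eqref{eq:apriori} first at small scales and then at large scales.

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
By \eqref{eq:liminf} there are $R_j\to0$ such that $U_j=R_jU(R_j\,\cdot)$ is
bounded in $L^q(B_1)$. For $\frac14\le|z|\le\frac12$, the field $U_j$ is smooth
in $B_{1/8}(z)$, so Theorem \ref{thm:Lq} gives $|U_j(z)|\le C$. With
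$r_j=R_j/4$ we obtain
\[
 \frac1{r_j}\int_{B_{2r_j}\setminus B_{r_j}}|U|^3\,dx\le Cr_j^{n-4}
 \longrightarrow0 .
\]
By Theorem \ref{thm:removable}, $(U,P)$ extends smoothly to $\R^n$.

Now choose $R_j\to\infty$ such that $R_jU(R_j\,\cdot)$ is bounded in $L^q(B_1)$.
Estimate \eqref{eq:apriori} gives $|U|\le C/R_j$ in $B_{R_j/8}$. Hence
$U\equiv0$, and then $\nabla P=0$.
\end{proof}

\section{The counterexamples: proof of Theorems \ref{thm:singular} and
\ref{thm:entire}}\label{sec:examples}

In this section $n\ge8$, and we write
\[
 r=|x'|,\qquad m=n-1\ge7,\qquad\mu=m-2\ge5 .
\]

\subsection{Reduction to a profile equation}

Given $\rho=\rho(r)$, set
\begin{equation}\label{eq:ansatz}
 v(r)=r^{1-m}\int_0^r\rho(s)s^{m-1}\,ds,\qquad
 U=\Bigl(v\,\frac{x'}r,\ -x_n\rho\Bigr),\qquad P=\rho-\frac{v^2}2 .
\end{equation}
The first $m$ components of $U$ form the gradient of a radial function
$\varphi(x')$ with $\Delta\varphi=\rho$. So $\diver U=0$. The first $m$ momentum
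equations read $\nabla(-\Delta\varphi+\frac12|\nabla\varphi|^2+P)=0$, and they
hold by the choice of $P$. The last one reads
$x_n(\Delta\rho-v\rho'+\rho^2)=0$. Thus $(U,P)$ solves \eqref{eq:NS} wherever
\begin{equation}\label{eq:ODE}
 \rho''+\Bigl(\frac{m-1}r-v\Bigr)\rho'+\rho^2=0 .
\end{equation}

\subsection{The singular solution}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Take $\rho=\mu\kappa r^{-2}$, so that $v=\kappa/r$. The left side of
\eqref{eq:ODE} equals $\mu\kappa r^{-4}\,(m\kappa-2(m-4))$, which vanishes by
the definition of $\kappa$. So \eqref{eq:cone} is a smooth solution off the axis.

On bounded sets, $|U_*|+|P_*|\le Cr^{-2}$ and $|\nabla U_*|\le Cr^{-3}$. The
function $r^{-a}$ is locally integrable for $a<m$, and $m\ge7$. This gives the
stated integrability, as well as $U_*H_*\in L^1_\loc$, where
$H_*=\frac12|U_*|^2+P_*$.

To cross the axis, multiply a test function by a cutoff $\chi(r/\eps)$ that
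vanishes for $r<\eps$ and equals one for $r>2\eps$. Its gradient is
$O(\eps^{-1})$ and is supported, within a bounded set, on a set of measure
$O(\eps^m)$. The resulting errors in the definition of the weak gradient and in
\eqref{eq:NS} are $O(\eps^{m-5})$. In \eqref{eq:energy} only the component of the
flux along $x'/r$ contributes. That component is
\[
 \partial_r\tfrac12|U_*|^2-\frac\kappa rH_*=O(r^{-5}),
\]
so the error is $O(\eps^{m-6})$. All errors tend to zero.
\end{proof}

\subsection{Positivity of the regular profile}

\begin{Prop}\label{prop:profile}
For $m\ge7$, equation \eqref{eq:ODE}, with $v$ as in \eqref{eq:ansatz}, has a
solution on $[0,\infty)$ such that $\rho(|x'|)$ is smooth on $\R^m$,
$\rho(0)=1$, and
\begin{equation}\label{eq:profile}
 0<\rho\le\min\{1,n^2r^{-2}\},\qquad 0<-r\rho'<\mu\rho\qquad\text{for }r>0 .
\end{equation}
\end{Prop}

\begin{proof}
The integral equation $\rho'=r^{1-m}\int_0^r(v\rho'-\rho^2)s^{m-1}ds$ with
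$\rho(0)=1$ has a solution in $C^1[0,\delta]$ for small $\delta$, by
contraction. It defines a smooth function of $x'$, by elliptic regularity for
the system $\Delta\varphi=\rho$, $\Delta\rho=\nabla\varphi\cdot\nabla\rho-\rho^2$.
Let $[0,r_*)$ be the maximal interval on which the solution exists and is
positive. On $(0,r_*)$ we have $v>0$. We also have $\rho'<0$, because
$(r^{m-1}e^{-\varphi}\rho')'=-r^{m-1}e^{-\varphi}\rho^2$.

\step{Step 1. An autonomous system.}
Let a dot denote $r\,d/dr$. The positive Emden--Fowler variables
\[
 Z=-\frac{r\rho'}\rho,\qquad V=rv,\qquad Q=\frac{r^2\rho}Z
\]
satisfy
\[
 \dot Z=Z(Q+V+Z-\mu),\qquad\dot Q=Q(m-2Z-Q-V),\qquad\dot V=QZ-\mu V .
\]
Put $\zeta=Z/\mu$, $\eta=1-\zeta$ and $\sigma=\zeta\eta$. Our aim is to show
that $\zeta<1$. Define $f$ and $g$ by
\begin{equation}\label{eq:fg}
 Q+V=m\eta+f,\qquad V=\mu\sigma+2\zeta(f-g).
\end{equation}
Then $Q+V+Z-\mu=2\eta+f$ and $\dot Q+\dot V=Q(2\zeta-f)-\mu V$. Hence
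\begin{align}
 \dot\zeta&=\zeta(2\eta+f),\label{eq:zeta}\\
 \dot f&=4m\sigma-V(\mu+2\zeta-f)+f\,(2\zeta+m\zeta-m\eta-f).\label{eq:f}
\end{align}
Differentiating $f-g=V/(2\zeta)-\mu\eta/2$ gives
\[
 \dot f-\dot g=\tfrac\mu2(4-\mu)\sigma+\mu\zeta f-(f-g)(m\eta+2\mu\zeta+f).
\]
Subtract this from \eqref{eq:f} and use \eqref{eq:fg} to obtain
\begin{equation}\label{eq:g}
 \dot g=\sigma\Bigl(8+2\mu\eta-\frac{\mu^2}2\Bigr)+(\mu+4)\sigma f+2\zeta f^2
 -g\bigl(m\eta-4\zeta^2+(1+2\zeta)f\bigr).
\end{equation}
We shall show that the solution never leaves the region
\begin{equation}\label{eq:region}
 \zeta<1,\qquad f<f_0(\zeta):=\frac25\,\sigma,\qquad
 g<g_0(\zeta):=\gamma\,\sigma,\quad\text{where }\gamma=\frac{13}{20}-\frac\zeta8 .
\end{equation}

\step{Step 2. The solution starts in the region.}
Near $r=0$, both $Z$ and $V$ equal $r^2/m+O(r^4)$, and $Q=m+O(r^2)$. So $f$ and
$g$ are smooth even functions of $r$ that vanish at $0$. Write
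$f=f_1\zeta+O(r^4)$ and $g=g_1\zeta+O(r^4)$. Comparing the terms of order $r^2$
in \eqref{eq:f} and \eqref{eq:g}, and using $\mu\ge5$, we find
\[
 f_1=\frac{8+4\mu-\mu^2}{\mu+4}\le\frac13<\frac25,\qquad
 g_1=\frac{8+2\mu-\mu^2/2}{\mu+4}\le\frac{11}{18}<\frac{13}{20}.
\]
Thus \eqref{eq:region} holds for small $r>0$.

\step{Step 3. The edge of the region.}
Let $0<\zeta<1$, and let primes on $f_0$ and $g_0$ denote $d/d\zeta$. At a point
with $f=f_0$ and $g=g_0$, write
\[
 \dot f-f_0'\dot\zeta=\sigma E_1,\qquad\dot g-g_0'\dot\zeta=\sigma E_2 .
\]
At such a point $\dot\zeta=\sigma(2+\frac25\zeta)$ and
$V=\sigma(\mu-\frac14\zeta(2-\zeta))$. So \eqref{eq:f} and \eqref{eq:g} give
\begin{align*}
 E_1={}&4m-\bigl(\mu-\tfrac14\zeta(2-\zeta)\bigr)
 \bigl(\mu+2\zeta-\tfrac25\sigma\bigr)\\
 &+\tfrac25\bigl(2\zeta+m(2\zeta-1)-\tfrac25\sigma\bigr)
 -\tfrac25(1-2\zeta)\bigl(2+\tfrac25\zeta\bigr),\\
 E_2={}&8+2\mu\eta-\tfrac12\mu^2+\tfrac25(\mu+4)\sigma+\tfrac8{25}\zeta\sigma\\
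 &-\gamma\bigl(m\eta-4\zeta^2+\tfrac25(1+2\zeta)\sigma\bigr)
 -\bigl(\tfrac{13}{20}-\tfrac{31}{20}\zeta+\tfrac38\zeta^2\bigr)
 \bigl(2+\tfrac25\zeta\bigr).
\end{align*}
We claim that $E_1<0$ and $E_2<0$. Recall that $m=\mu+2$. For $\mu\ge5$,
\begin{align*}
 \partial_\mu E_1&=4-2\mu-2\zeta+\tfrac25\sigma+\tfrac14\zeta(2-\zeta)
 +\tfrac25(2\zeta-1)\le5-2\mu<0,\\
 \partial_\mu E_2&=2\eta-\mu+\tfrac25\sigma-\gamma\eta\le3-\mu<0 .
\end{align*}
It therefore suffices to take $\mu=5$ and $m=7$. Expanding, we get
\begin{align*}
 -100E_1&=60-218\zeta+197\zeta^2+20\zeta^3+10\zeta^4\\
 &=(60-223\zeta+217\zeta^2)+5\zeta(1-2\zeta)^2+10\zeta^4,\\
 -200E_2&=(70-321\zeta+379\zeta^2)+80\zeta^3+20\zeta^4 .
\end{align*}
The two quadratics in parentheses are positive, since
\[
 223^2=49729<52080=4\cdot60\cdot217,\qquad
 321^2=103041<106120=4\cdot70\cdot379 .
\]
This proves the claim.

\step{Step 4. The solution cannot leave the region.}
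Suppose that \eqref{eq:region} first fails at some $r_1<r_*$. On $(0,r_1)$,
\eqref{eq:zeta} gives $\dot\zeta\le3\eta$, so $r^3\eta$ is nondecreasing. Hence
$0<\zeta(r_1)<1$, and one of the following two cases occurs at $r_1$.

\emph{Case 1: $f=f_0$ and $g\le g_0$.} By \eqref{eq:fg} and \eqref{eq:f},
\[
 \dot f-f_0'\dot\zeta=\sigma E_1-2\zeta(\mu+2\zeta-f_0)(g_0-g)<0,
\]
because $f_0\le\frac1{10}$.

\emph{Case 2: $g=g_0$ and $f\le f_0$.} By \eqref{eq:zeta} and \eqref{eq:g}, we
have $\dot g-g_0'\dot\zeta=\sigma E_2-(f_0-f)A$, where
\begin{align*}
 A&=(\mu+4)\sigma+2\zeta(f+f_0)-(1+2\zeta)g_0-\zeta g_0'\\
  &=V+4\sigma+2\zeta f_0-(\zeta g_0)' .
\end{align*}
The second line uses \eqref{eq:fg}. Now $\zeta g_0=\zeta^2\eta\gamma$, and
$\eta\gamma$ is decreasing on $(0,1)$. So
$(\zeta g_0)'\le2\gamma\sigma<4\sigma$. Since $V>0$, we get $A>0$ and
$\dot g-g_0'\dot\zeta<0$.

In each case a function that is negative on $(0,r_1)$ vanishes at $r_1$ with
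negative derivative. This is impossible, so \eqref{eq:region} holds on
$(0,r_*)$.

\step{Step 5. Conclusion.}
We have $Z<\mu$ on $(0,r_*)$, so $r^\mu\rho$ is increasing. Also $\rho\le1$,
$|\rho'|\le\mu/r$ and $0<v\le r/m$. If $r_*$ were finite, the solution would
continue past $r_*$ and stay positive. Hence $r_*=\infty$. Finally,
\eqref{eq:fg} and \eqref{eq:region} give $Q<m+1$. So $r^2\rho=QZ\le n^2$, which
completes the proof of \eqref{eq:profile}.
\end{proof}

\subsection{The smooth entire solution}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
Insert the profile of Proposition \ref{prop:profile} into \eqref{eq:ansatz}.
This gives a smooth solution on $\R^n$. It is nonzero, since
$U(0,x_n)=(0,-x_n)$. By \eqref{eq:profile}, $\rho\le C/(1+r^2)$ and
$v\le Cr/(1+r^2)$, which proves \eqref{eq:entire}. Using also
$|\rho'|\le\mu\rho/r$ and $v'=\rho-(m-1)v/r$, we have
\[
 |U|\le\frac{C|x|}{|x'|^2},\qquad|P|\le\frac C{|x'|^2},\qquad
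 |\nabla U|\le\frac{C|x|}{|x'|^3}.
\]
For $0\le a<n-1$ one has $\int_{B_R}|x'|^{-a}\,dx=C_aR^{n-a}$. Taking $a=2q$
gives $\cM_{q,n}(U)<\infty$ for $q<\frac{n-1}2$. Taking $a=6$ and $a=3$, which
is allowed because $n\ge8$, gives \eqref{eq:all}.
\end{proof}

\end{document}
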